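\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator*{\LIM}{LIM}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{A short proof of the Erd\H{o}s discrepancy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Tao's theorem that every sequence of unit vectors in a real or complex Hilbert space has unbounded sums along homogeneous arithmetic progressions. It uses no case of the Elliott conjecture, no result on multiplicative functions in short intervals, no sieve and no zero-free region. The deepest fact about primes that it quotes is Mertens' estimate for $\sum_{p\le x}1/p$.

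A counterexample would produce a probability measure on the circle that has little mass near the origin and is almost invariant under multiplication by most primes. The almost invariance comes from estimating a partition function in two ways. A bilinear estimate then shows that the irrationals have measure zero, and a comparison of the atoms at $1/q$ and $1/q^2$ shows that the rationals do too.
\end{abstract}

\section{Introduction}

Let $H$ be a real or complex Hilbert space. The \emph{discrepancy} of a sequence $f\colon\N\to H$ is
$$\sup_{n,d\in\N}\big\|f(d)+f(2d)+\dots+f(nd)\big\|_H .$$
This paper gives a new proof of the following theorem of Tao \cite{tao}.

\begin{theorem}[Vector-valued discrepancy theorem]\label{main}
No sequence of unit vectors in a real or complex Hilbert space has finite discrepancy.
\end{theorem}

The case $H=\R$ is the problem posed by Erd\H{o}s \cite{erdos}.

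\begin{corollary}[Erd\H{o}s discrepancy problem]
For every $f\colon\N\to\{-1,+1\}$, the sums $\sum_{j=1}^n f(jd)$ with $n,d\in\N$ are unbounded.
\end{corollary}

Tao's proof, surveyed by Soundararajan \cite{sound}, begins with a reduction to random completely multiplicative functions due to the {\tt Polymath5} project \cite{polymath}. It then invokes the logarithmically averaged two-point Elliott conjecture \cite{tao-elliott}, whose proof combines the entropy decrement argument, a restriction estimate for the primes, and the work of Matom\"aki, Radziwi{\l}{\l} and Tao on short intervals \cite{mr,mrt}. This leaves functions that resemble $\chi(n)n^{it}$ for a Dirichlet character $\chi$. These are treated with the Vinogradov--Korobov zero-free region and a further analysis of Euler products and character sums.

We keep the first reduction, but never ask what the multiplicative functions resemble. We study instead the \emph{spectral measure}: the measure on $\T=\R/\Z$ whose $h$th Fourier coefficient is an average over $n$ of the correlations between the terms in positions $n$ and $n+h$. Three examples, not needed for the proof, show what must be ruled out.

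\begin{example}[Dirichlet character]\label{ex1}
The non-principal character $\chi_3$ modulo $3$ has discrepancy $1$, but vanishes at multiples of $3$. Its spectral measure consists of equal atoms at $1/3$ and $2/3$.
\end{example}

\begin{example}[Borwein--Choi--Coons function]\label{ex2}
Filling in the zeros of $\chi_3$ gives the $\pm1$-valued function $\tilde\chi_3(n)=\sum_{k\ge0}1_{3^k|n}\,\chi_3(n/3^k)$, whose partial sums grow only logarithmically \cite{bcc}. Its spectral measure has an atom of mass $3/q^2$ at each reduced fraction with denominator $q\in\{3,9,27,\dots\}$.
\end{example}

\begin{example}[Continuous spectrum]\label{ex3}
Let $\nu$ be the uniform probability measure on $[1/4,3/4]$, and let $f(n)\in L^2(\nu)$ be the unit vector $\theta\mapsto e^{2\pi in\theta}$. The spectral measure is $\nu$. The sums with $d=1$ are bounded, although those with $d=2$ are not.
\end{example}

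All that we need from a counterexample to Theorem \ref{main} is contained in the next statement. We write $e(\theta)=e^{2\pi i\theta}$, and $\mu(\alpha)$ for the mass $\mu(\{\alpha\})$ of a point.

\begin{proposition}[Spectral reduction]\label{reduction}
Suppose that some sequence of unit vectors has discrepancy $C<\infty$. Then there is a Borel probability measure $\mu$ on $\T$, with real Fourier coefficients $c(h)=c(-h)=\int e(h\theta)\,d\mu(\theta)$, such that
\begin{align}
\int\Big|\sum_{j=1}^Je(j\theta)\Big|^2\,d\mu(\theta)&\le 4C^2 &&(J\in\N),\tag{A}\label{A}\\
\mu(\alpha)&\le d\,\mu(\{\theta:d\theta=\alpha\}) &&(\alpha\in\T,\ d\in\N),\tag{B}\label{B}\\
\sum_{p\nmid m}\frac{|c(pm)-c(m)|^2}{p}&\le 200 &&(m\in\N).\tag{D}\label{D}
\end{align}
\end{proposition}

We prove \eqref{A} and \eqref{B} in Section \ref{sec-fourier}, and the \emph{decoupling inequality} \eqref{D} in Section \ref{sec-decouple}. Each of the three is needed: the measures in Examples \ref{ex1} (once normalised), \ref{ex2} and \ref{ex3} violate only \eqref{B}, only \eqref{A}, and only \eqref{D}, respectively. Sections \ref{sec-irr} and \ref{sec-rat} show that the three are incompatible.

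\begin{proposition}[Irrational frequencies]\label{irr}
If $\mu$ is as in Proposition \ref{reduction}, then $\mu(\T\setminus(\Q/\Z))=0$.
\end{proposition}

\begin{proposition}[Rational frequencies]\label{rat}
If $\mu$ is as in Proposition \ref{reduction}, then $\mu(\Q/\Z)=0$.
\end{proposition}

Since $\mu(\T)=1$, these three propositions prove Theorem \ref{main}.

Several of the ideas are borrowed. We carry out the {\tt Polymath5} reduction with Bochner's theorem, as Frantzikinakis does in \cite[Section 2]{frantz}, following Frantzikinakis and Host. That paper also avoids short-interval results, but for weighted variants that do not include the original problem. The use of logarithmic averages, and the strategy of removing a condition $p|n$ one scale at a time, come from \cite{tao-elliott}. Our proof of \eqref{D} is a dual form of the entropy decrement argument, in the dyadic version of Tao and Ter\"av\"ainen \cite{tt,tt-odd}; see also McNamara \cite{mcnamara}. In place of Shannon entropy it uses the ``annealed bound'' $\E\log Z\le\log\E Z$ familiar from statistical mechanics.

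The closest earlier work is \cite{tt}, where logarithmic correlation sequences of bounded multiplicative functions are shown to be uniform limits of periodic sequences, with a symmetry under multiplication by units. Proposition \ref{irr} and Lemma \ref{symmetry} are elementary counterparts of that result. The device of applying the decoupling twice to obtain a bilinear sum is also from \cite{tt}, where it is credited to Radziwi{\l}{\l}. Frantzikinakis and Host \cite{fh} used the entropy decrement argument to exclude irrational eigenvalues for the Liouville function. We therefore claim no novelty for the general plan of passing to a stationary limit and locating its spectrum.

The simplification comes from three points, for which we know of no published source.
\begin{itemize}
\item The partition function gives \eqref{D} in about a page, and uniformly in $m$. (The corresponding bound in \cite[Theorem 3.1]{tt-odd} grows linearly with $m$.) This allows both primes in the bilinear sum to come from the same range.
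\item Because of \eqref{A}, the minor arcs have summable measures. The Borel--Cantelli lemma then replaces any equidistribution theorem for primes.
\item The inequality \eqref{B} replaces the analysis of functions resembling $\chi(n)n^{it}$ by a comparison of two atoms.
\end{itemize}

\begin{remark}
As written, the argument gives no rate of growth for the discrepancy. It also does not reprove the Elliott-type theorem of \cite{tao-elliott}; the point is that this theorem is not needed.
\end{remark}

\subsection{Notation and quoted results}

The letter $p$ is reserved for primes, and $\N=\{1,2,\dots\}$. Both $X\ll Y$ and $X=O(Y)$ mean that $|X|$ is at most an absolute constant times $Y$; a subscript marks a permitted dependence of the constant. The distance from $\theta$ to the nearest integer is $\|\theta\|$. Random objects are set in boldface, and $\E$ is expectation. We fix a generalised limit $\LIM$, that is, a positive linear functional on bounded sequences that extends the ordinary limit (for instance, the limit along a non-principal ultrafilter).

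Apart from basic measure theory and the definition and Euler product of a Dirichlet series $\sum_n\chi(n)n^{-s}$ for $s>1$, we quote three classical results.
\begin{itemize}
\item \emph{Bochner's theorem} \cite[\S1.4.3]{rudin}. A positive definite function on a countable abelian group that equals $1$ at the identity is the expected value of a random character of the group.
\item \emph{Mertens' estimate} \cite[Theorem 427]{hw}. One has $\sum_{p\le x}1/p=\log\log x+O(1)$ for $x\ge3$.
\item \emph{Dirichlet's approximation theorem} \cite[Theorem 185]{hw}. For irrational $\theta$, infinitely many reduced fractions $a/q$ satisfy $|\theta-a/q|<1/q^2$.
\end{itemize}

\section{Reduction to a measure on the circle}\label{sec-fourier}

Let $f\colon\N\to H$ be a sequence of unit vectors with discrepancy $C<\infty$. Replacing the inner product by its real part, we may assume that $H$ is real.

We first average over dilations. Let $\Phi_N$ be the set of divisors of $(N!)^N$. Multiplication by a prime $p\le N$ moves at most a proportion $1/N$ of $\Phi_N$ outside $\Phi_N$, so $|d\Phi_N\,\triangle\,\Phi_N|=o(|\Phi_N|)$ for each fixed $d\in\N$. Put
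$$K(a,b):=\LIM_{N\to\infty}\frac1{|\Phi_N|}\sum_{r\in\Phi_N}\langle f(ra),f(rb)\rangle\qquad(a,b\in\N).$$
This kernel is real, symmetric and positive semi-definite, with $K(a,a)=1$ and $K(da,db)=K(a,b)$. Since $\|\sum_{j=1}^Jf(r(n+j))\|_H\le2C$, we also have
\begin{equation}\label{short}
\sum_{i,j=1}^JK(n+i,n+j)\le4C^2\qquad(n,J\in\N).
\end{equation}
The value $K(a,b)$ depends only on $a/b$, and so defines a positive definite function on the multiplicative group of positive rationals. Bochner's theorem provides a random character $\g$ of this group with $K(a,b)=\E\,\g(a)\overline{\g(b)}$. Its real and imaginary parts are random sequences $\bu,\bv\colon\N\to[-1,1]$ with
\begin{equation}\label{uv}
K(a,b)=\E\big[\bu(a)\bu(b)+\bv(a)\bv(b)\big].
\end{equation}

Next we average over translations. For a bounded function $F$ on $\N$, let
$$\M_nF(n):=\LIM_{N\to\infty}\frac{\sum_{n\le N}F(n)/n}{\sum_{n\le N}1/n}.$$
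This is a positive linear functional with $\M_n1=1$, and
$$\M_nF(n+1)=\M_nF(n),\qquad \M_n1_{d|n}F(n)=\frac1d\,\M_nF(dn),$$
because in each identity the two numerators differ by a quantity bounded in $N$. In particular, $\M_n$ assigns to a periodic function its average over a period.

Set $c(h):=\M_nK(n,n+|h|)$ for $h\in\Z$. For integers $i,j\ge0$ and $d\ge1$, the properties above give
\begin{equation}\label{corr}
\M_nK(n+i,n+j)=c(i-j),\qquad \M_n1_{d|n}K(n+di,n+dj)=\frac{c(i-j)}d.
\end{equation}
By the first identity, $c$ is positive definite on $\Z$. It is real and even, with $c(0)=1$. Bochner's theorem now gives a probability measure $\mu$ on $\T$ with $c(h)=\int e(h\theta)\,d\mu(\theta)$. Applying $\M_n$ to \eqref{short} yields \eqref{A}.

For \eqref{B}, let $D_J(\theta):=\frac1J\sum_{j=1}^Je(j\theta)$ and
$$F(n):=\frac1{J^2}\sum_{i,j=1}^Je((j-i)\alpha)K(n+di,n+dj).$$
Then $F\ge0$, so $\M_n1_{d|n}F(n)\le\M_nF(n)$. By \eqref{corr}, this says that
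$$\frac1d\int|D_J(\theta-\alpha)|^2\,d\mu(\theta)\le\int|D_J(d\theta-\alpha)|^2\,d\mu(\theta).$$
As $J\to\infty$, the functions $D_J$ converge boundedly to the indicator function of $\{0\}$, and \eqref{B} follows.

\section{The decoupling inequality}\label{sec-decouple}

We now prove \eqref{D}. By \eqref{corr}, the difference $c(m)-c(pm)$ measures how much the correlation at distance $pm$ changes on conditioning on $p|n$. The idea is that there are too few sign patterns for this change to be large at many primes.

Fix $m$, and for $k\ge1$ put
$$\delta_p:=c(m)-c(pm),\qquad \mathcal P_k:=\{p\nmid m:\ 2^{k-2}<p\le2^{k-1}\},\qquad S_k:=\sum_{p\in\mathcal P_1\cup\dots\cup\mathcal P_k}\frac{\delta_p^2}p.$$
We must show that $S_k\le200$ for every $k$. For $n\in\N$, $p\in\mathcal P_k$ and $x\in[-1,1]^{2^k}$, define
$$\xi_p(n,x):=\sum_{i=1}^p\Big(1_{p|n+mi}-\frac1p\Big)x_ix_{i+p}.$$
For fixed $x$, this is a function of $n \bmod p$ with mean zero. Since $p\nmid m$, exactly one $i$ in the sum has $p|n+mi$, so $|\xi_p|\le2$.

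Define $W_k(n,x)$ for $x\in[-1,1]^{2^k}$ by $W_0:=0$ and
\begin{equation}\label{rec}
W_k(n,x):=W_{k-1}(n,x')+W_{k-1}(n+2^{k-1}m,x'')+\frac1{16}\sum_{p\in\mathcal P_k}\delta_p\,\xi_p(n,x),
\end{equation}
where $x'$ and $x''$ are the first and second halves of $x$. The associated partition function is
$$Z_k(n):=\sum_{x\in\{-1,+1\}^{2^k}}\exp W_k(n,x).$$
Both $W_k$ and $Z_k$ depend on $n$ only through its residues modulo the primes of $\mathcal P_1\cup\dots\cup\mathcal P_k$. Under $\M_n$ these residues are independent and uniform, by the Chinese remainder theorem.

\begin{lemma}[Upper bound]\label{upper}
We have $2^{-k}\,\M_n\log Z_k(n)\le\log2+S_k/256$.
\end{lemma}

\begin{proof}
Let $\E'$ denote the average over the residues of $n$ modulo the primes of $\mathcal P_k$, with the residues modulo smaller primes held fixed. The first two terms on the right of \eqref{rec} are constant for this average. For fixed $x$, the $\xi_p$ with $p\in\mathcal P_k$ are independent. By convexity, $e^{\lambda\xi_p}\le\cosh2\lambda+\frac12\xi_p\sinh2\lambda$ for real $\lambda$, so
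$$\E'e^{\lambda\xi_p}\le\cosh2\lambda\le e^{2\lambda^2}.$$
Taking $\lambda=\delta_p/16$ and summing over $x=(x',x'')$, we get
$$\E'Z_k(n)\le Z_{k-1}(n)\,Z_{k-1}(n+2^{k-1}m)\exp\Big(\frac1{128}\sum_{p\in\mathcal P_k}\delta_p^2\Big).$$
Now use Jensen's inequality $\E'\log Z_k\le\log\E'Z_k$ and average over the remaining residues:
$$\M_n\log Z_k(n)\le2\,\M_n\log Z_{k-1}(n)+\frac1{128}\sum_{p\in\mathcal P_k}\delta_p^2.$$
Divide by $2^k$, which is at least $2p$ for $p\in\mathcal P_k$. The lemma follows by induction, starting from $Z_0=2$.
\end{proof}

\begin{lemma}[Lower bound]\label{lower}
We have $2^{-k}\,\M_n\log Z_k(n)\ge S_k/128$.
\end{lemma}

\begin{proof}
The function $W_k(n,x)$ is affine in each coordinate of $x$, so its maximum on $[-1,1]^{2^k}$ is attained at a vertex. Hence $W_k(n,x)\le\log Z_k(n)$ on the whole cube. We apply this to the vectors $\bu_{n,k}:=(\bu(n+mi))_{i=1}^{2^k}$ and $\bv_{n,k}:=(\bv(n+mi))_{i=1}^{2^k}$, obtaining
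$$w_k:=\M_n\E\big[W_k(n,\bu_{n,k})+W_k(n,\bv_{n,k})\big]\le2\,\M_n\log Z_k(n).$$
For $p\in\mathcal P_k$, translation invariance together with \eqref{uv} and \eqref{corr} gives
$$\M_n\E\big[\xi_p(n,\bu_{n,k})+\xi_p(n,\bv_{n,k})\big]=p\,\M_n\Big(1_{p|n}-\frac1p\Big)K(n,n+pm)=\delta_p.$$
The two halves of $\bu_{n,k}$ are $\bu_{n,k-1}$ and $\bu_{n+2^{k-1}m,\,k-1}$, and likewise for $\bv$. Thus \eqref{rec} implies
$$w_k=2w_{k-1}+\frac1{16}\sum_{p\in\mathcal P_k}\delta_p^2.$$
Since $w_0=0$ and $2^k<4p$ for $p\in\mathcal P_k$, induction gives $2^{-k}w_k\ge S_k/64$, as required.
\end{proof}

Together the two lemmas give $S_k\le256\log2<200$. This proves \eqref{D}, and with it Proposition \ref{reduction}. From now on we use only the properties of $\mu$ listed in that proposition.

\section{Excluding irrational frequencies}\label{sec-irr}

In this section we prove Proposition \ref{irr}. Multiplication by a product of two random primes hardly changes $\mu$, but it spreads out any point that is far from rationals of small denominator. If such points carried much mass, there would be more mass near the origin than \eqref{A} allows.

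Let $Q$ be a sufficiently large integer, and define the minor arcs
$$\mathfrak m_Q:=\{\theta\in\T:\ \|k\theta\|\ge Q^{-5}\text{ for all integers }1\le k\le Q^2\}.$$
Let $I$ be the set of integers in $(Q^6,\exp(Q^{1/3})]$, and put $L:=\sum_{p\in I}1/p$. By Mertens' estimate, $L=(\frac13+o(1))\log Q$; in particular $L\ge1$. Let $\p_1,\p_2$ be independent random primes, each equal to $p\in I$ with probability $1/(Lp)$.

\begin{lemma}[Bilinear estimate]\label{bilinear}
If $\theta\in\mathfrak m_Q$ and $1\le h\le Q$, then $\E\,e(h\p_1\p_2\theta)\ll Q^{-1/6}$.
\end{lemma}

\begin{proof}
Put $\alpha:=h\theta$, so that $\|k\alpha\|\ge Q^{-5}$ for $1\le k\le Q$. Apply the Cauchy--Schwarz inequality in $\p_1$, extend the sum over primes to all of $I$, and expand the square:
$$|\E\,e(\p_1\p_2\alpha)|^2\le\sum_{n\in I}\frac{|\E\,e(n\p_2\alpha)|^2}n=\E\sum_{n\in I}\frac{e(n(\p_1-\p_2)\alpha)}n.$$
The last sum over $n$ always has modulus at most $Q^{1/3}$. If $\|(\p_1-\p_2)\alpha\|\ge\frac12Q^{-5}$, then the partial sums of the geometric series $e(n(\p_1-\p_2)\alpha)$ have modulus at most $Q^5$, and summation by parts improves the bound to $Q^5/Q^6=1/Q$.

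Fix $\p_1$, and consider the values of $\p_2$ for which $\|(\p_1-\p_2)\alpha\|<\frac12Q^{-5}$. Two distinct such values $p,p'$ satisfy $\|(p-p')\alpha\|<Q^{-5}$, and hence $|p-p'|>Q$. The $j$th smallest of them therefore exceeds $jQ$, so their total probability is at most
$$\sum_{j\le\exp(Q^{1/3})}\frac1{jQ}\ll Q^{-2/3}.$$
Altogether $|\E\,e(\p_1\p_2\alpha)|^2\ll Q^{-1}+Q^{1/3}Q^{-2/3}\ll Q^{-1/3}$.
\end{proof}

If $m$ is divisible by at most one prime in $I$, then \eqref{D} and the bound $|c|\le1$ give $\E|c(\p_1m)-c(m)|^2\le204/L$. We use this with $m=h$, and then with $m=h\p_2$ for each value of $\p_2$. By Cauchy--Schwarz,
\begin{equation}\label{two}
\E\,c(h\p_1\p_2)=c(h)+O(L^{-1/2})\qquad(1\le h\le Q).
\end{equation}
The same holds for $-Q\le h\le0$, as $c$ is even.

Take $J:=\lceil L^{1/4}\rceil$, and consider the Fej\'er kernel
$$F_J(\theta):=\frac1J\Big|\sum_{j=1}^Je(j\theta)\Big|^2=\sum_{|h|<J}\Big(1-\frac{|h|}J\Big)e(h\theta).$$
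For $\theta\in\mathfrak m_Q$, Lemma \ref{bilinear} gives $\E F_J(\p_1\p_2\theta)=1+O(JQ^{-1/6})\ge\frac12$. Since $F_J$ is non-negative everywhere, \eqref{two} and \eqref{A} yield
$$\frac12\mu(\mathfrak m_Q)\le\int\E F_J(\p_1\p_2\theta)\,d\mu(\theta)=\int F_J\,d\mu+O(JL^{-1/2})\ll_C(\log Q)^{-1/4}.$$
The right-hand side is summable along the sequence $Q=2^{2^r}$, $r\in\N$. By the Borel--Cantelli lemma, $\mu$-almost every $\theta$ lies in only finitely many of the corresponding sets $\mathfrak m_Q$.

However, every irrational $\theta$ lies in infinitely many of them. Indeed, take a reduced fraction $a/q$ with $|\theta-a/q|<1/q^2$ and $q$ arbitrarily large, and choose $Q=2^{2^r}$ with $2Q^2\le q<2Q^4$. For $1\le k\le Q^2$ we have $q\nmid ka$, so
$$\|k\theta\|\ge\frac1q-\frac k{q^2}\ge\frac1{2q}>\frac1{4Q^4}\ge Q^{-5}.$$
Thus $\theta\in\mathfrak m_Q$, and Proposition \ref{irr} follows.

\section{Excluding rational frequencies}\label{sec-rat}

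It remains to prove Proposition \ref{rat}. We first show that the mass of a rational depends only on its denominator, as it does in Example \ref{ex2}.

\begin{lemma}[Symmetry of atoms]\label{symmetry}
If $q\ge2$ and $a$ is coprime to $q$, then $\mu(a/q)=\mu(1/q)$.
\end{lemma}

\begin{proof}
Let $R\subset\T$ be the set of reduced fractions with denominator $q$, and let $G$ be the subgroup of those $b\in(\Z/q\Z)^\times$ for which $\mu(b\alpha)=\mu(\alpha)$ for all $\alpha\in R$. We must show that $G$ is the whole group.

Call a prime $p\nmid q$ \emph{exceptional} if its residue class is not in $G$. Multiplication by such a prime permutes the finite set $R$ without preserving the masses. Hence $\mu(\alpha)-\mu(p\alpha)\ge\eta$ for some $\alpha\in R$, where $\eta>0$ depends only on $\mu$ and $q$. For this $\alpha$, bounded convergence gives
$$\lim_{M\to\infty}\frac1M\sum_{m\le M}\big(c(pm)-c(m)\big)e(-mp\alpha)=\mu(\{\theta:p\theta=p\alpha\})-\mu(p\alpha)\ge\eta.$$
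Applying Cauchy--Schwarz, and bounding the terms with $p|m$ trivially, we obtain
$$\eta^2\le\frac4p+\liminf_{M\to\infty}\frac1M\sum_{m\le M,\ p\nmid m}|c(pm)-c(m)|^2.$$
Divide by $p$ and sum over any finite set of exceptional primes. By \eqref{D}, the right-hand sides add up to at most $\sum_p4/p^2+200$. So the reciprocals of the exceptional primes have a finite sum.

If $G$ were a proper subgroup, some non-principal Dirichlet character $\chi$ modulo $q$ would equal $1$ on $G$. We would then have $\sum_{p:\chi(p)\ne1}1/p<\infty$, and for $s>1$ the Euler product would give
$$\Big|\sum_{n=1}^\infty\frac{\chi(n)}{n^s}\Big|\ge\zeta(s)\prod_{p:\chi(p)\ne1}\frac{p-1}{p+1}.$$
The product is positive, so the right-hand side tends to infinity as $s\to1^+$. But the partial sums of $\chi$ are bounded by $q$, so the left-hand side is at most $q$ by summation by parts. This contradiction proves the lemma.
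\end{proof}

We can now finish the proof. By \eqref{A} we have $J^2\mu(0)\le4C^2$ for all $J$, so $\mu(0)=0$. For $q\ge2$, the quantity
$$\Big|\sum_{j=1}^Je(j/q)\Big|^2=\frac{\sin^2(\pi J/q)}{\sin^2(\pi/q)}$$
is periodic in $J$, with mean $1/(2\sin^2(\pi/q))\ge q^2/(2\pi^2)$. Restricting the integral in \eqref{A} to finitely many of the points $1/q$ and averaging over $J$, we find that
\begin{equation}\label{energy}
\sum_{q\ge2}q^2\mu(1/q)\le8\pi^2C^2.
\end{equation}
On the other hand, the $q$ solutions of $q\theta=1/q$ in $\T$ are the fractions $(1+jq)/q^2$ with $0\le j<q$, all of which are reduced. So \eqref{B} with $d=q$ and Lemma \ref{symmetry} give $\mu(1/q)\le q^2\mu(1/q^2)$, that is,
$$q^2\mu(1/q)\le(q^2)^2\mu(1/q^2).$$
The terms of the convergent series \eqref{energy} are therefore non-decreasing along $q,q^2,q^4,\dots$, which forces $\mu(1/q)=0$ for every $q\ge2$. By Lemma \ref{symmetry}, every rational has mass zero. This proves Proposition \ref{rat} and completes the proof of Theorem \ref{main}. \qed

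\end{document}
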